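\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\kk}{{\mathbf k}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\id}{{\mathrm{id}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Classification of toric domains]{The symplectic classification of star-shaped toric domains in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two open star-shaped toric domains in $\RR^4$ are symplectomorphic if and only if their moment images agree up to reflection in the diagonal. No convexity, smoothness or genericity is assumed. The proof rests on a rigidity property of the product Lagrangian tori near the boundary, which we detect with microlocal projectors. We also give a construction which shows that the classification fails in every higher dimension, even for convex toric domains.
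\end{abstract}

\maketitle

\section{Introduction}

An open subset of $\RR^{2n}$, regarded as a symplectic manifold in its own right, remembers only part of the geometry of its boundary. One would like to know which part. For toric domains the problem is very concrete. Let
$$\mu\colon \RR^{2n}=\CC^n\to\RR^n_{\ge0},\qquad \mu(z)=(\pi|z_1|^2,\dots,\pi|z_n|^2),$$
and for $\Omega\subset\RR^n$ set $X_\Omega=\mu^{-1}(\Omega)$. Does the symplectomorphism type of $X_\Omega$ determine $\Omega$?

If $\Omega$ avoids the coordinate hyperplanes, then $X_\Omega=\TT^n\times\Omega$ is a subset of $T^*\TT^n$, and there is a classical answer.

\begin{theorem}[Benci, Sikorav \cite{sik}]\label{thm:sik}
Let $\Omega,\Omega'\subset\RR^n_{>0}$ be open and simply connected. Then $X_\Omega$ and $X_{\Omega'}$ are symplectomorphic if and only if $\Omega'=A\Omega+v$ for some $A\in GL(n,\ZZ)$ and $v\in\RR^n$.
\end{theorem}

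The reason is that the product Lagrangian tori $L(x)=\mu^{-1}(x)$ cannot be displaced in $T^*\TT^n$. This mechanism is lost for the toric domains of most interest, which contain the origin. Every $L(x)$ is displaceable in $\RR^{2n}$, and many of these tori can be folded into domains whose moment images are far from $x$, see \cite{ho}. In this paper we show that in dimension four enough rigidity survives near the boundary to recover all of $\Omega$.

\subsection{The classification}
Call a bounded, relatively open neighborhood $\Omega$ of the origin in $\RR^2_{\ge0}$ \emph{star-shaped} if $t\overline\Omega\subset\Omega$ for $0\le t<1$. Equivalently, its \emph{profile} $\Gamma=\overline\Omega\smallsetminus\Omega$ is a continuous arc which meets each ray of the quadrant exactly once. The interiors of all bounded convex, concave and monotone toric domains are of this kind. Let $\sigma(r,s)=(s,r)$. Our main result is the following.

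\begin{theorem}\label{main}
Let $\Omega,\Omega'\subset\RR^2_{\ge0}$ be star-shaped. The open toric domains $X_\Omega$ and $X_{\Omega'}$ are symplectomorphic if and only if $\Omega'=\Omega$ or $\Omega'=\sigma\Omega$.
\end{theorem}

The symplectomorphism is not assumed to extend to the boundary in any sense. The proof shows that it must nevertheless respect the boundary tori. Call a point of $\Gamma$ \emph{regular} if it lies neither on an axis nor on the diagonal. Call a point of $\Gamma$ off the axes a \emph{bend} if none of its neighborhoods in $\Gamma$ is a straight segment.

\begin{theorem}\label{thm:tori}
Let $\phi\colon X_\Omega\to X_{\Omega'}$ be a symplectomorphism, with $\Omega$ and $\Omega'$ star-shaped. There is an $A\in\{\id,\sigma\}$ with $\Omega'=A\Omega$ and with the following property. If $p_j\in\Omega$ converge to a regular bend $p\in\Gamma$, then the distance between the sets $\phi(L(p_j))$ and $L(Ap)$ tends to zero.
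\end{theorem}

The restriction to bends is necessary, as the action of $U(2)$ on the ball shows. So is the restriction to dimension four.

\begin{theorem}\label{thm:high}
For every $n\ge3$ there are bounded convex open toric domains $X_{\Omega_1},X_{\Omega_2}\subset\RR^{2n}$ which are symplectomorphic, although no permutation of the coordinates takes $\Omega_1$ to $\Omega_2$.
\end{theorem}

These examples have flat faces, and the following remains unresolved.

\begin{question}
For $n\ge3$, is a smooth strictly convex toric domain in $\RR^{2n}$ determined, up to permutation of the coordinates, by the symplectomorphism type of its interior?
\end{question}

\subsection{The shape invariant and other earlier work}
Floer, Hofer and Wysocki \cite{fhw} classified open ellipsoids and open polydisks. For general domains the action spectrum is, under nondegeneracy assumptions, an invariant of the interior \cite{cfhw}, while the boundary itself is not \cite{eh}. Hutchings' zeta function \cite{hut} extracts from the spectrum the points where a toric profile meets the axes.

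The closest results to Theorem \ref{main} are recent. Hind and Kerman \cite{hk} compute the Hamiltonian shape invariant of the domains
$$\Omega(f)=\{0\le r<1,\ 0\le s<f(r)\},\qquad f\ge1,$$
and deduce that the symplectomorphism type of $X_{\Omega(f)}$ determines $f$ on the right half of the unit interval. Further shape computations are given in \cite{ho,hz1,hz2}. Hind and Kerman also report that Hutchings has announced rigidity of the profile for generic strictly convex toric domains in $\RR^4$.

In these computations the shape is built from $\Omega\cup\sigma\Omega$ and an infinite strip along an axis. As emphasized in \cite{hk}, it therefore forgets the part of the profile in the strip, and it forgets on which side of the diagonal a given feature lies. Theorem \ref{main} shows that the symplectic manifold forgets neither. For example, if $f$ is continuous and nonincreasing, then $X_{\Omega(f)}$ determines $f$ on all of $[0,1]$.

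\begin{remark}
The actions and indices of closed characteristics do not suffice to prove Theorem \ref{main}, even for smooth strictly convex domains. Start with a symmetric profile of nonvanishing curvature, and add two small disjoint bumps on one side of the diagonal. Form a second domain by moving one bump to its mirror position. The two domains have the same volume, the same set $\Omega\cup\sigma\Omega$, and closed characteristics with the same actions and indices. By Theorem \ref{main} they are not symplectomorphic.
\end{remark}

\subsection{The method}
Each $m\in\ZZ^2$ defines a loop in the torus which acts on $\RR^4$, and hence a Seidel-type element $z^m$ (compare \cite{sei}) of action $\ip mx$ at $L(x)$. Near a bend of the profile, suitable elements $z^m$ can be cut off like bump functions. On the other hand, for a small neighborhood of a nonmonotone torus $L(p)$, every such element is either close to being invertible or is divisible by a definite amount of action. This dichotomy is preserved by symplectomorphisms. It forces the image of $L(p)$ to concentrate at a single torus, or else along a straight piece of the profile.

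We work with the microlocal projectors of Tamarkin \cite{tam} and Chiu \cite{chiu}, in the form developed by B.~Zhang \cite{zh1,zh2} and by Kuo, Shende and Zhang \cite{ksz}. Our use of them is modeled on Varolgunes' Mayer--Vietoris property for relative symplectic cohomology \cite{var}, and on the picture from mirror symmetry in which the $z^m$ are monomials on an analytic space lying over $\Omega$.

\section{The proof of Theorem \ref{main} modulo two propositions}

The map $(z_1,z_2)\mapsto(z_2,z_1)$ proves one direction of Theorem \ref{main}. For the other, fix a symplectomorphism $\phi\colon X_\Omega\to X_{\Omega'}$, and let $\Gamma$ and $\Gamma'$ be the profiles. The angular coordinate
$$\alpha(x)=\frac{x_2}{x_1+x_2}$$
identifies each profile with $[0,1]$. The regular points of a profile form two open arcs, which we call its \emph{halves}. The following two propositions are proved in Sections \ref{sec:rel} and \ref{sec:quad}.

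\begin{proposition}\label{prop:rel}
There is a relation between points of $\Gamma$ and points of $\Gamma'$ with the following properties. They also hold with $(\Gamma,\Gamma',\phi)$ replaced by $(\Gamma',\Gamma,\phi^{-1})$, for the same relation.
\begin{enumerate}
\item If $Z\subset\Gamma$ is a closed arc of regular points, or a single regular point, then the set of points related to some point of $Z$ is connected.
\item If $p\in\Gamma$ is a regular bend, there is an $A_p\in\{\id,\sigma\}$ such that $A_pp$ is the only point related to $p$. For all $p'\in\Gamma$ near $p$, the point $A_pp'$ lies on $\Gamma'$ and is related to $p'$.
\item If $p_j\in\Omega$ converge to a regular bend $p$, then the distance between $\phi(L(p_j))$ and $L(A_pp)$ tends to zero.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:quad}
If neither $\Gamma$ nor $\Gamma'$ has a regular bend, then $\Omega'=\Omega$ or $\Omega'=\sigma\Omega$.
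\end{proposition}

\begin{proof}[Proof of Theorems \ref{main} and \ref{thm:tori}]
In (2), the map $A_p$ takes a neighborhood of $p$ in $\Gamma$ onto a neighborhood of $A_pp$ in $\Gamma'$. Hence $A_pp$ is a regular bend of $\Gamma'$, and $p$ is the only point related to it. In particular, if one profile has a regular bend then so does the other. By Proposition \ref{prop:quad} we may assume that a half $H$ of $\Gamma$ contains a bend.

\medskip\noindent{\bf Step 1.} \emph{The map $A_p$ is the same for all bends $p\in H$.} Suppose that $A_{p_1}\ne A_{p_2}$, where $p_2$ lies between $p_1$ and the diagonal. The points $x_i=A_{p_i}p_i$ lie in different halves of $\Gamma'$. Choose $p'$ strictly between $p_1$ and $p_2$, and close to $p_2$. It is related to $x'=A_{p_2}p'$, and $x_2$ lies between $x'$ and the diagonal. Thus $x_2$ lies between $x'$ and $x_1$. By (1), the point $x_2$ is related to a point of the arc from $p_1$ to $p'$. This is a contradiction, since $x_2$ is related only to $p_2$.

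\medskip\noindent{\bf Step 2.} Write $A$ for this common map, and let $H'$ be the half of $\Gamma'$ which contains the images of the bends of $H$. Step 1 applies equally to $H'$. So $A$ is a bijection from the bends of $H$ to the bends of $H'$, and $AH$ agrees with $H'$ near each of them. Every component of the complement of the bends in $H$ or $H'$ is a straight segment with a bend as one of its endpoints. Such a segment is determined by its germ at that bend and by its interval of angles. Therefore $AH=H'$.

\medskip\noindent{\bf Step 3.} Let $K$ and $K'$ be the remaining halves of $\Gamma$ and $\Gamma'$. Bends of $H$ and $H'$ are related only to each other, so a bend of $K$ is related to a bend of $K'$, and conversely. If $K$ has a bend, it follows that its map $A_p$ equals $A$, and Step 2 gives $AK=K'$. Otherwise $AK$ and $K'$ are straight segments from the same point of the diagonal to the same axis. The area of $\Omega$ is the volume of $X_\Omega$, so $\Omega$ and $\Omega'$ have equal areas, and again $AK=K'$.

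Hence $\Omega'=A\Omega$, and $A_p=A$ for every regular bend $p$. Theorem \ref{thm:tori} now follows from (3).
\end{proof}

\section{The proof of Proposition \ref{prop:rel}}\label{sec:rel}

For $m\in\ZZ^2$ and $x\in\RR^2$ we write $\deg m=m_1+m_2$ and $e(x)=\min\{x_1,x_2\}$. For $V\subset\RR^2$ we write $h_V(m)=\sup_{x\in V}\ip mx$.

\subsection{Projectors}\label{sub:proj}
Let $\kk=\ZZ/2$. For a manifold $M$, the Tamarkin category $\mathcal D(M)$ consists of the objects $F$ of the derived category of sheaves of $\kk$-vector spaces on $M\times\RR_t$ with $F\star\kk_{[0,\infty)}\cong F$, where $\star$ is convolution in $t$. Translation by $a$ in $t$ is denoted by $T_a$, and for $a\ge0$ there are natural maps $\tau_a\colon F\to T_aF$. For a continuous function $f$ on $M$ we set $\kk(f)=\kk_{\{t\ge f\}}$, so that $\kk(f)\star\kk(g)=\kk(f+g)$. We write $\int_y$ for the derived pushforward with proper supports along a variable $y$.

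A \emph{kernel} is an object of $\mathcal D(\RR^2\times\RR^2)$. Kernels are multiplied by the rule $(FG)(q,q'')=\int_{q'}F(q,q')\star G(q',q'')$, with unit $\one=\kk_{\{q=q',\,t\ge0\}}$. Identify $\RR^4$ with $T^*\RR^2$. We use the following two facts, for which see \cite{zh1,zh2,ksz}.

\begin{itemize}
\item[(K1)] Each open set $W\subset\RR^4$ determines a kernel $P_W$ and a morphism $\iota\colon P_W\to\one$. If $W'\subset W$, then $\iota$ induces isomorphisms $P_WP_{W'}\cong P_{W'}$ and $P_{W'}P_W\cong P_{W'}$.
\item[(K2)] For each compactly supported Hamiltonian diffeomorphism $\Phi$ of $\RR^4$ there is an invertible kernel $K$, constructed in \cite{gks}, with $KP_WK^{-1}\cong P_{\Phi(W)}$ for all $W$.
\end{itemize}
The kernel $P_W$ represents the projection onto the left orthogonal of the objects microsupported outside $W$. It is a formal consequence of (K1), with $W'=W$, that for all kernels $F$ and $G$ the map $\iota$ induces bijections
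\begin{equation}\label{eq:univ}
\begin{aligned}
\Hom(P_WF,P_WG)&\cong\Hom(P_WF,G),\\
\Hom(FP_W,GP_W)&\cong\Hom(FP_W,G).
\end{aligned}
\end{equation}

For an open set $V\subset\RR^2$ we abbreviate $P_{X_V}$ to $P_V$. To describe these kernels we recall Chiu's quantization of the flow of $\pi|z|^2$ on $\CC$, from \cite[Proposition 3.10]{chiu}. Put $\xi=(q-q')/2$ and $\eta=(q+q')/2$. For $-1/2<\theta<0$ the flow has the generating function
$$g_\theta(q,q')=\xi^2\cot(\pi|\theta|)-\eta^2\tan(\pi|\theta|).$$
Let $\mathcal F=\kk(g_{-1/4})=\kk(-qq')$. Integrating out the middle variable gives
$$\mathcal F^2\cong\kk_{\{q=-q',\,t\ge0\}}[-1],\qquad \mathcal F^4\cong\one[-2],$$
and, as families over $-1/4<\theta<0$, also $\mathcal F\,\kk(g_\theta)\cong\kk(g_{\theta-1/4})$. So the families $\mathcal S_{\theta-k/4}=\mathcal F^k\kk(g_\theta)$, $k\in\ZZ$, glue to an object $\mathcal S$ over $\RR_\theta$. This is the quantization. It satisfies $\mathcal S_0\cong\one$, and $\mathcal S_{\theta+1}\cong\mathcal S_\theta[2]$ as families. The external product of two copies, still denoted by $\mathcal S$, quantizes the torus action on $\RR^4$. Define an exact functor from $\mathcal D(\RR^2_x)$ to kernels by
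$$E(G)=\int_{\theta,x}G(x)\star\kk(-\ip\theta x)\star\mathcal S_\theta\,[2].$$
The third fact we quote is Zhang's formula \cite[Section 3]{zh1}.
\begin{itemize}
\item[(K3)] Let $G_V=\kk_{V\times[0,\infty)}$. Then $E$ takes the natural map $G_V\to G_{\RR^2}$ to $\iota\colon P_V\to\one$.
\end{itemize}

\subsubsection{Size}
For a kernel $F$ set
$$R^{k,a}(F)=\Hom(F[2k],T_aF),\qquad k\in\ZZ,\ a\in\RR.$$
These spaces form a bigraded ring $R(F)$ in which the $\tau_a\in R^{0,a}(F)$ are central. The \emph{size} of $F$ is $\|F\|=\inf\{a\ge0\mid \tau_a=0\text{ in }R(F)\}$, compare \cite{ai}. The size of a direct sum is the maximum of the sizes, and the size of a product is at most that of either factor. In a distinguished triangle, the size of each term is at most the sum of the other two sizes.

By (K1), $\|P_{V'}F\|\le\|P_VF\|$ whenever $X_{V'}\subset X_V$. By (K3) there are distinguished triangles
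\begin{equation}\label{eq:mv}
P_{V_1\cap V_2}F\to P_{V_1}F\oplus P_{V_2}F\to P_{V_1\cup V_2}F\xrightarrow{+1}.
\end{equation}
Therefore
\begin{equation}\label{eq:size}
\|P_{V_1\cup V_2}F\|\le\max_i\|P_{V_i}F\|+\|P_{V_1\cap V_2}F\|\le2\max_i\|P_{V_i}F\|,
\end{equation}
and the size for a finite disjoint union is the maximum of the sizes. If $F=P_W$ and $N$ is an open set containing $\mu(W)$, then (K1) and \eqref{eq:mv} give
\begin{equation}\label{eq:supp}
P_NF\cong F,\qquad P_{V\cap N}F\cong P_VF.
\end{equation}

\begin{lemma}\label{lem:trick}
Suppose that $\|F\|<\infty$, that $0\le u<v$, and that $\tau_u$ is divisible by $\tau_v$ in $R(F)$. Then $\|F\|\le u$.
\end{lemma}

\begin{proof}
Write $\tau_u=\tau_v\zeta$ and $\nu=\tau_{v-u}\zeta\in R^{0,0}(F)$. Then $\tau_u=\tau_u\nu^l$ for all $l$, and $\nu^l=\tau_{l(v-u)}\zeta^l$ vanishes for large $l$.
\end{proof}

\subsubsection{Monomials}
The periodicity of $\mathcal S$ gives isomorphisms $E(\kk(\ip mx)\star G)\cong E(G)[2\deg m]$ for $m\in\ZZ^2$, natural in $G$. We choose those for $m$ and $-m$ to be inverse to each other. If $a\ge h_V(m)$, there is a restriction map $\kk(\ip mx)\star G_V\to T_aG_V$. Applying $E$ we obtain
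$$z^m_a\in R^{\deg m,\,a}(P_V).$$
By naturality these elements commute with the maps $P_{V'}\to P_V$ for $V'\subset V$, and
\begin{equation}\label{eq:mono}
z^0_a=\tau_a,\qquad \tau_bz^m_a=z^m_{a+b},\qquad z^m_az^{-m}_{a'}=\tau_{a+a'}.
\end{equation}
We use the same symbols for the induced elements of $R(P_VF)$.

\subsection{The ring of a small square}

\begin{lemma}\label{lem:bars}
Let $U=(a_1,b_1)\times(a_2,b_2)$ with $b_1,b_2>0$, and let $\ell(m)$ be the smaller of $h_U(m+(1,0))-h_U(m)$ and $h_U(m+(0,1))-h_U(m)$. Then $R^{k,a}(P_U)$ is a product of copies of $\kk$, one for each $m\in\ZZ^2$ with
$$\deg m=k\qquad\text{and}\qquad h_U(m)\le a<h_U(m)+\ell(m).$$
Multiplication by $\tau_b$ is the identity on the factors present at both $a$ and $a+b$, and is zero on the others. In particular $\|P_U\|=\min\{b_1,b_2\}$.
\end{lemma}

\begin{proof}
Let $\Tr F=\int_qF(q,q)$. By \eqref{eq:univ} and adjunction,
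\begin{equation}\label{eq:dual}
R^{k,a}(P_U)\cong\Hom(P_U[2k],T_a\one)\cong\Hom\bigl(\Tr P_U[2k+2],\kk_{[a,\infty)}\bigr).
\end{equation}

We first compute the trace in one variable. For a quadratic form $Q$ with $d$ nonpositive eigenvalues, $\int\kk(Q)\cong\kk_{[0,\infty)}[-d]$, by restriction to the span of the corresponding eigenvectors. Put $u=\pi|\theta|$. For $k=0,1,2,3$ the trace of $\mathcal F^k\kk(g_\theta)$ is $\int\kk(Q)$, shifted by $[-1]$ when $k\ge2$, where $Q$ is respectively
\begin{gather*}
-\eta^2\tan u,\qquad \xi^2(\cot u+1)-\eta^2(\tan u+1),\\
\xi^2\cot u,\qquad \xi^2(\cot u-1)+\eta^2(1-\tan u).
\end{gather*}
So $\Tr\mathcal S$ is the constant family $\kk_{[0,\infty)}[-1]$ over $(-1,0)$, and the constant family $\kk_{[0,\infty)}[-3]$ over $(-5/4,-1]$. Periodicity now determines all its cohomology sheaves. There are no Ext groups of degree at least two between them, so
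$$\Tr\mathcal S\cong\bigoplus_{i\in\ZZ}\kk_{\{-\theta\in[i,i+1),\ t\ge0\}}[-2i-1].$$

Let $h(\vartheta)=\max\{a_1\vartheta,b_1\vartheta\}$. Then $\int_xG_{(a_1,b_1)}\star\kk(-\theta x)[1]\cong\kk(h(-\theta))$. The set $\{\vartheta\in[i,i+1)\mid h(\vartheta)\le t\}$ is a nonempty compact interval if $h(i)\le t<h(i+1)$, and otherwise it is empty or half-open. Hence
$$\Tr P_{(a_1,b_1)}\cong\bigoplus_{i\in\ZZ}\kk_{[h(i),h(i+1))}[-2i-1],$$
where empty intervals are omitted.

The sheaf $\Tr P_U$ is the convolution of the traces of the two factors of $U$. For $\ell\le\ell'$ we have
$$\kk_{[0,\ell)}\star\kk_{[0,\ell')}\cong\kk_{[0,\ell)}\oplus\kk_{[\ell',\ell+\ell')}[-1].$$
So the part of $\Tr P_U$ in even degrees is $\bigoplus_m\kk_{[h_U(m),\,h_U(m)+\ell(m))}[-2\deg m-2]$. Finally, $\operatorname{RHom}(\kk_{[u,v)},\kk_{[a,\infty)})$ is $\kk$, in degree zero, when $u\le a<v$, and vanishes otherwise. With \eqref{eq:dual} this proves the first two claims. The last follows because $\ell(m)\le\ell(0)=\min\{b_1,b_2\}$.
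\end{proof}

The next lemma is the dichotomy mentioned in the introduction. It uses the fact that, in dimension four, the actions in a fixed degree are discrete.

\begin{lemma}\label{lem:dich}
Let $U\subset\RR^2_{>0}$ be a square with center $(r,s)$ and side $2\rho$, and suppose that $c=|s-r|-2\rho>0$. Let $f\in R^{k,a}(P_U)$ be an element which is not divisible by $\tau_c$. Then there is an $m'$ with $\deg m'=k$ such that $v=a-h_U(m')$ lies in $[0,c)$ and $f$ is divisible by $\tau_v$. If moreover
$$\delta=h_U(m')+h_U(-m')<\min\{c,\|P_U\|\},$$
then $ff^*=\tau_{v+\delta}$ for some $f^*\in R(P_U)$.
\end{lemma}

\begin{proof}
The sequence $i\mapsto h_U(k-i,i)$ is monotone with steps of size at least $c$. By Lemma \ref{lem:bars}, $f$ has a nonzero component in the factor of some $m'$ with $h_U(m')\in(a-c,a]$, and this $m'$ is unique. Thus $f=\tau_vg$, where $g\in R^{k,h_U(m')}(P_U)$ is not divisible by $\tau_c$. Modulo multiples of $\tau_c$, this last space is one-dimensional.

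Let $w=z^{m'}_{h_U(m')}$ and $w^*=z^{-m'}_{h_U(-m')}$, so that $ww^*=\tau_\delta$. If $w$ were divisible by $\tau_c$, Lemma \ref{lem:trick} would give $\|P_U\|\le\delta$. Hence $g=w+\tau_cg'$ for some $g'$. Then $gw^*=\tau_\delta(1+\nu)$, where $\nu=\tau_{c-\delta}g'w^*\in R^{0,0}(P_U)$ is nilpotent. Take $f^*=w^*(1+\nu)^{-1}$.
\end{proof}

\subsection{The relation}
A \emph{square in $\Omega$} is an open square $U\subset\RR^2$, with sides parallel to the axes, which meets $\Omega$ and satisfies $\overline U\cap\RR^2_{\ge0}\subset\Omega$. For such a square set
$$F_U=P_{\phi(X_U)}.$$
Since $X_\Omega$ is star-shaped, the restriction of $\phi$ to any compact subset extends to a compactly supported Hamiltonian diffeomorphism of $\RR^4$. This is the extension after restriction principle, see \cite{schlenk}. By (K2), the rings $R(F_U)$ and $R(P_U)$ are isomorphic, compatibly with the gradings and the $\tau_a$. In particular $\|F_U\|=\|P_U\|$.

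For $p\in\Gamma$ and $x\in\Gamma'$ define
$$\beta(p,x)=\limsup_{U\to p,\ V\to x}\|P_VF_U\|,$$
where $U$ and $V$ range over squares in $\Omega$ and $\Omega'$ which shrink to $p$ and $x$. We declare $p$ and $x$ to be \emph{related} if $\beta(p,x)>0$. The function $\beta$ is upper semicontinuous, and $\beta(p,x)\le\min\{e(p),e(x)\}$ by Lemma \ref{lem:bars}. So a point on an axis is related to nothing.

Choose an extension of $\phi$ from a compact set containing $X_U$ and $\phi^{-1}(X_V)$. Conjugating by its kernel gives
$$\|P_VF_U\|=\|P_{\phi^{-1}(X_V)}P_U\|.$$
Thus $\beta$ is also the function associated with $\phi^{-1}$, provided that all products of kernels are taken in the opposite order. Everything in Section \ref{sub:proj} is symmetric under this reversal. Hence each statement below has a counterpart with the roles of $\Gamma$ and $\Gamma'$ exchanged, which we call its \emph{mirror}.

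\subsubsection{Probes}
For an open set $I\subset\RR$ let
$$\Sigma(I)=\{x\in\RR^2\mid x_1+x_2>0,\ \alpha(x)\in I\}.$$
Let $p=(r,s)$ be a regular point of $\Gamma$. A \emph{probe at $p$} is a sequence of squares $U_j$ in $\Omega$ which shrink to $p$ and for which, writing $F_j=F_{U_j}$, the limit
$$b(I)=\lim_{j\to\infty}\|P_{\Sigma(I)}F_j\|$$
exists for every open interval $I$ with rational endpoints. Every sequence of squares shrinking to $p$ has a subsequence which is a probe. For $x\in\Gamma'$ set $b(x)=\inf\{b(I)\mid\alpha(x)\in I\}$. This is an upper semicontinuous function. We call $S=\{x\in\Gamma'\mid b(x)>0\}$ the \emph{support} of the probe.

We have $\|F_j\|\to e(p)$. Since $\phi$ is a homeomorphism, $\mu(\phi(X_{\overline U_j}))$ eventually leaves every compact subset of $\Omega'$. So it lies in the open $\kappa_j$-neighborhood $N_j$ of $\Gamma'$, for some $\kappa_j\to0$. By \eqref{eq:supp} we may replace $\Sigma(I)$ by
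$$N_j(I)=\Sigma(I)\cap N_j$$
in the definition of $b(I)$. As $j\to\infty$, the sets $N_j(I)$ accumulate only at points $y\in\Gamma'$ with $\alpha(y)\in\overline I$.

\begin{lemma}\label{lem:basic}
Every probe at $p$ has the following properties.
\begin{enumerate}
\item $b(x)\le\min\{e(p),e(x)\}$.
\item For each closed arc $J\subset\Gamma'$ and each $\epsilon>0$ there is an open interval $I\supset\alpha(J)$ with $\limsup_j\|P_{\Sigma(I)}F_j\|\le2\max_Jb+\epsilon$. In particular $\max b\ge e(p)/2$.
\item $b(x)\le4\beta(p,x)$.
\end{enumerate}
Conversely, if $\beta(p,x)>0$, then $x$ is in the support of some probe at $p$.
\end{lemma}

\begin{proof}
For small $I\ni\alpha(x)$ and large $j$, the set $N_j(I)$ lies in a small square around $x$. So (1) follows from Lemma \ref{lem:bars}.

For (2), take a minimal cover of $\alpha(J)$ by intervals $I_i$ with $b(I_i)\le\max_Jb+\epsilon/2$. It splits into two families of disjoint intervals, and we apply \eqref{eq:size}.

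For (3), cover the compact set $\mu(\phi(X_{\overline U_j}))$ by finitely many squares in $\Omega'$ which meet it, have side less than $1/j$, and form four families of disjoint squares. By \eqref{eq:supp} and two applications of \eqref{eq:size}, $\|P_{\Sigma(I)}F_j\|$ is at most $4\max\|P_VF_j\|$, where $V$ ranges over those squares of the cover which meet $\Sigma(I)$. Now let $j\to\infty$, and then shrink $I$ to $\alpha(x)$.

For the converse, take $U_j\to p$ and $V_j\to x$ with $\|P_{V_j}F_{U_j}\|\to\beta(p,x)$, and pass to a probe. Each $\Sigma(I)$ with $\alpha(x)\in I$ eventually contains $V_j$, so $b(x)\ge\beta(p,x)$.
\end{proof}

\subsection{Cutting off a monomial}
The following is the main step.

\begin{proposition}\label{prop:key}
Fix a probe at $p=(r,s)$. Let $J\subset\Gamma'$ be a closed arc with endpoints $y_0$ and $y_1$. Let $x\in J$, $m\in\ZZ^2$ and $0<\epsilon<\min\{b(x),|s-r|\}$. Suppose that
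$$\ip m{y-x}<\epsilon\ \text{ for all }y\in J,\qquad \ip m{y_i-x}+b(y_i)<\epsilon\ \text{ for }i=0,1.$$
Then:
\begin{enumerate}
\item $\ip mx\in r\deg m+(s-r)\ZZ$;
\item $b(y)\le\epsilon$ for every $y\notin J$, and for every $y\in J$ with $\ip my\ne\ip mx$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $k=\deg m$. Choose $a<\ip mx+\epsilon$ which is larger than $\max_{y\in J}\ip my$ and larger than both numbers $\ip m{y_i}+b(y_i)$.

\medskip\noindent{\bf Step 1.} \emph{An endomorphism of $F_j$.} Choose $\gamma_i$ with $b(y_i)<\gamma_i<a-\ip m{y_i}$. Let $I$ be an open interval slightly larger than $\alpha(J)$, and set
$$V_1=N_j(I),\qquad V_2=N_j(\RR\smallsetminus\alpha(J)).$$
For large $j$ we have $V_1\cup V_2=N_j$, and $V_1\cap V_2$ is the disjoint union of two open sets $W_0$ and $W_1$, close to $y_0$ and $y_1$. If $I$ is close enough to $\alpha(J)$, then for all large $j$
$$h_{V_1}(m)\le a,\qquad h_{W_i}(m)\le a-\gamma_i,\qquad\|P_{W_i}F_j\|<\gamma_i.$$
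Hence $z^m_a=\tau_{\gamma_i}z^m_{a-\gamma_i}=0$ on $P_{W_i}F_j$. It follows that the map
$$(\iota\circ z^m_a,\,0)\colon P_{V_1}F_j[2k]\oplus P_{V_2}F_j[2k]\to T_aF_j$$
vanishes on $P_{V_1\cap V_2}F_j[2k]$. By \eqref{eq:mv} and \eqref{eq:supp} it extends to an element $f_j\in R^{k,a}(F_j)$.

Multiplication by $P_V$ is a ring homomorphism $R(F_j)\to R(P_VF_j)$, which we write as $f\mapsto f_V$. By \eqref{eq:univ}, the element $f_V$ is characterized by $\iota\circ f_V=f\circ\iota$. Therefore
\begin{equation}\label{eq:local}
(f_j)_V=z^m_a\ \text{ if }V\subset V_1,\qquad (f_j)_V=0\ \text{ if }V\subset V_2.
\end{equation}
Below, ``$V$ is near $y$'' means that $V=N_j(I')$, where $I'$ is a sufficiently short rational interval containing $\alpha(y)$ and $j$ is sufficiently large. Then $h_V(\pm m)$ is as close as we like to $\pm\ip my$. Also $V\subset V_1$ if $y\in J$, and $V\subset V_2$ if $y\notin J$.

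\medskip\noindent{\bf Step 2.} \emph{For large $j$, the element $f_j$ is not divisible by $\tau_\epsilon$.} Let $V$ be near $x$, and put $a'=h_V(-m)$, so that $a+a'<\epsilon$. By \eqref{eq:mono} and \eqref{eq:local},
\begin{equation}\label{eq:inv}
\tau_{a+a'}=(f_j)_V\,z^{-m}_{a'}\quad\text{in }R(P_VF_j).
\end{equation}
If $f_j$ were divisible by $\tau_\epsilon$, Lemma \ref{lem:trick} would give $\|P_VF_j\|<\epsilon$. For large $j$ this contradicts $b(x)>\epsilon$.

\medskip\noindent{\bf Step 3.} Since $\epsilon<|s-r|$, Lemma \ref{lem:dich} applies to $f_j\in R(F_j)\cong R(P_{U_j})$ for large $j$. It gives $m'_j$ of degree $k$ such that $f_j$ is divisible by $\tau_{v_j}$, where $v_j=a-h_{U_j}(m'_j)$. By Step 2, $0\le v_j<\epsilon$. As $r\ne s$, the vectors $m'_j$ are bounded. Pass to a subsequence on which $m'_j=m'$ is constant. Then
$$v_j\to v=a-\ip{m'}p\le\epsilon,\qquad \delta_j=h_{U_j}(m')+h_{U_j}(-m')\to0.$$
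By the second part of Lemma \ref{lem:dich}, for large $j$ there are $f_j^*\in R(F_j)$ with
\begin{equation}\label{eq:unit}
f_jf_j^*=\tau_{v_j+\delta_j}.
\end{equation}
We claim that $b(y)\le v$ unless $y\in J$ and $\ip my=\ip{m'}p$. Let $V$ be near $y$.

\medskip\noindent\emph{Case 1: $y\notin J$.} Then $(f_j)_V=0$, and \eqref{eq:unit} gives $\|P_VF_j\|\le v_j+\delta_j$.

\medskip\noindent\emph{Case 2: $y\in J$ and $\ip my<a-v$.} Fix $v'$ with $v<v'<a-\ip my$. Then $(f_j)_V=z^m_a=\tau_{v'}z^m_{a-v'}$. By \eqref{eq:unit}, $\tau_{v_j+\delta_j}$ is divisible by $\tau_{v'}$ in $R(P_VF_j)$. Lemma \ref{lem:trick} gives $\|P_VF_j\|\le v_j+\delta_j$.

\medskip\noindent\emph{Case 3: $y\in J$ and $\ip my>a-v$.} Then $a'=h_V(-m)$ satisfies $a+a'<v_j$. Equation \eqref{eq:inv} holds for this $V$ as well, and its right side is divisible by $\tau_{v_j}$. Lemma \ref{lem:trick} gives $\|P_VF_j\|<v_j$.

\medskip
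This proves the claim. Since $b(x)>\epsilon\ge v$, we conclude that
$$\ip mx=\ip{m'}p=rk+(s-r)m'_2.$$
Both assertions follow.
\end{proof}

For a regular point $p=(r,s)$ let
$$\Lambda(p)=(r,r)+(s-r)\ZZ^2,$$
and let $\mathcal G$ be the set of integer $2\times2$ matrices which fix the vector $(1,1)$. The map $A\mapsto Ap$ is a bijection from $\mathcal G$ to $\Lambda(p)$. The point $Ap$ lies on the diagonal exactly when $A$ is singular, and in that case the image of $A$ is the diagonal. If Proposition \ref{prop:key} applies at $x$ with both $m=(1,0)$ and $m=(0,1)$, then $x\in\Lambda(p)$.

\begin{lemma}\label{lem:supp}
The support $S$ of a probe at $p$ is nonempty and connected. If $S$ contains a bend $x$ of $\Gamma'$, then $S=\{x\}$. Whenever $S=\{x\}$, we have $x\in\Lambda(p)$ and $e(p)\le e(x)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}, $S$ is nonempty and avoids the axes. Let $x\in S$ and $y\in\Gamma'\smallsetminus S$. Let $J$ be the arc which runs from $y$ through $x$ to an axis. Proposition \ref{prop:key} applies with $m=0$ and any small $\epsilon$, and it gives $S\subset J$. Hence $S$ is connected.

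Next we show that $S$ lies in a line. If not, it contains a closed arc $J$ which is not straight. Some linear function has a maximum on $J$ larger than its values at the endpoints $y_0$ and $y_1$. After perturbing and rescaling this function, we obtain $m\in\ZZ^2$ and a maximum point $x\in J$ of $\ip m\cdot$ with $\ip m{y_i-x}<-e(p)$. As $b\le e(p)$, Proposition \ref{prop:key} applies for all small $\epsilon$. It gives $b(y_i)=0$, contradicting $J\subset S$.

Now suppose that $S$ contains a bend $x$ and another point $y_1$. Since $S$ is straight, $x$ is an endpoint of $S$. So $b$ vanishes on the side of $x$ opposite to $y_1$. Choose $m$ with $\ip m{y_1-x}<-e(p)$. Given a small $\epsilon$, let $J$ be the arc from $y_1$ to a point $y_0$ just beyond $x$, so close to $x$ that $\ip m{y-x}<\epsilon$ on $J$. Proposition \ref{prop:key} gives $b(y_1)\le\epsilon$. Since $\epsilon$ is arbitrary, this contradicts $y_1\in S$.

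Finally, suppose that $S=\{x\}$. Applying Proposition \ref{prop:key} to a short arc around $x$ gives $x\in\Lambda(p)$. Let $I\ni\alpha(x)$ be a rational interval, and let $I'\subset I$ be a closed interval with $\alpha(x)$ in its interior. By Lemma \ref{lem:basic}(2), $\|P_{\Sigma(\RR\smallsetminus I')}F_j\|\to0$. The first inequality of \eqref{eq:size} then gives $e(p)=\lim\|F_j\|\le b(I)$. Hence $e(p)\le b(x)\le e(x)$.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{prop:rel}}
By Lemma \ref{lem:basic}, the set of points related to a regular point $p$ is the union of the supports of the probes at $p$. We prove the three assertions. Their mirrors then give the statement for $\phi^{-1}$.

\subsubsection{Proof of (1)}
Let $x_1$ and $x_2$ be related to points of $Z$, and let $y\in\Gamma'$ satisfy $\alpha(x_1)<\alpha(y)<\alpha(x_2)$. Choose probes $(U^1_j)$ and $(U^2_j)$ at points of $Z$ whose functions satisfy $b^1(x_1)>0$ and $b^2(x_2)>0$. Fix a positive $\epsilon$ smaller than these two numbers and smaller than $\frac12\min_Ze$. At stage $j$, call a square $U$ in $\Omega$ \emph{left-heavy} if
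$$\|P_{\Sigma(I)}F_U\|>\epsilon\quad\text{for } I=(-1,\ \alpha(y)+1/j),$$
and \emph{right-heavy} if the same holds for $I=(\alpha(y)-1/j,\ 2)$. By (K1), both properties pass from a square to any larger square in $\Omega$. For large $j$, the square $U^1_j$ is left-heavy and $U^2_j$ is right-heavy.

The closures of $U_j^1$ and $U_j^2$ lie in a set of the form
$$O_j=\{x\in\Omega\smallsetminus\lambda_j\overline\Omega\mid\alpha(x)\in I_j\},$$
where $\lambda_j\nearrow1$ and the open intervals $I_j$ shrink to $\alpha(Z)$. The sets $O_j$ are open and connected, and they converge to $Z$. So $U^1_j$ and $U^2_j$ are joined by a finite chain of squares with closures in $O_j$, in which each square contains or is contained in the next, and the intermediate squares have side less than $1/j$.

For large $j$, every square $U$ of the chain has $\|F_U\|>2\epsilon$. By \eqref{eq:size} and \eqref{eq:supp}, it is left-heavy or right-heavy. Hence some left-heavy square in the chain is adjacent to a right-heavy one, and the larger of the two is both. A subsequence of these larger squares is a probe at a point $p\in Z$. By Lemma \ref{lem:basic}(2), its support meets both $\{\alpha\le\alpha(y)\}$ and $\{\alpha\ge\alpha(y)\}$. The support is connected, so it contains $y$. Thus $y$ is related to $p$.

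\subsubsection{Proof of (2)}
Let $p=(r,s)$ be a regular bend.

\medskip\noindent{\bf Step 1.} \emph{Exactly one point is related to $p$.} Let $x$ be a regular point related to $p$. By the mirrors of Lemmas \ref{lem:basic} and \ref{lem:supp}, there is a probe at $x$ whose support contains $p$, and so equals $\{p\}$. Therefore
\begin{equation}\label{eq:back}
p\in\Lambda(x),\qquad e(x)\le e(p).
\end{equation}
In particular $p=Bx$ for some $B\in\mathcal G$, and $B$ is nonsingular since $p$ is off the diagonal. This leaves countably many possibilities for $x$. The profile $\Gamma'$ has only three nonregular points, so the set of points related to $p$ is countable. It is nonempty, and it is connected by (1). Hence it is a single point, which we call $x$.

Every probe at $p$ thus has support $\{x\}$. By Lemma \ref{lem:supp},
\begin{equation}\label{eq:forth}
x=Ap\ \text{ for a unique }A\in\mathcal G,\qquad e(p)\le e(x).
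\end{equation}

\medskip\noindent{\bf Step 2.} \emph{For all $p'\in\Gamma$ near $p$, the point $Ap'$ lies on $\Gamma'$ and is related to $p'$.} Fix $0<\epsilon<\min\{e(p)/2,|s-r|\}$, and let $J\subset\Gamma'$ be a closed arc of diameter less than $\epsilon/2$ with $x$ in its interior. The function $\beta$ is upper semicontinuous, and $\beta(p,\cdot)$ vanishes away from $x$. So for $p'=(r',s')$ close to $p$ we have $4\beta(p',y)<\epsilon/2$ for all $y$ outside the interior of $J$. We may also assume that $\epsilon<\min\{e(p')/2,|s'-r'|\}$.

Take a probe at $p'$, and let $x'$ be a maximum point of its function $b$. By Lemma \ref{lem:basic}, $b(x')>\epsilon$, while $b<\epsilon/2$ outside the interior of $J$. Hence $x'\in J$, and Proposition \ref{prop:key} applies at $x'$ with $m=(1,0)$ and $m=(0,1)$. So $x'\in\Lambda(p')$. For $p'$ close enough to $p$,
$$|x'-Ap'|\le|x'-x|+|Ap-Ap'|<\epsilon<|s'-r'|.$$
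Distinct points of $\Lambda(p')$ are at distance at least $|s'-r'|$, so $x'=Ap'$. This point lies in the support of the probe, as required.

\medskip\noindent{\bf Step 3.} \emph{The matrix $A$ is $\id$ or $\sigma$.} Suppose that $x$ lies on the diagonal. Then $A$ has rank one and its image is the diagonal, which meets $\Gamma'$ only at $x$. By Step 2, $Ap'=x$ for all $p'\in\Gamma$ near $p$. So $\Gamma$ is straight near $p$, which is a contradiction.

Therefore $x$ is regular, and both \eqref{eq:back} and \eqref{eq:forth} hold. Each of the numbers $x_2-x_1$ and $s-r$ is a nonzero integer multiple of the other, and $e(x)=e(p)$. Hence $x=p$ or $x=\sigma p$. Since $\id$ and $\sigma$ belong to $\mathcal G$, the uniqueness in \eqref{eq:forth} shows that $A$ is one of them.

\subsubsection{Proof of (3)}
Let $x=A_pp$. If the assertion fails, then along a subsequence the sets $\mu(\phi(L(p_j)))$ avoid a fixed disk around $x$. Choose squares $U_j\ni p_j$ shrinking to $p$, so small that the sets $\mu(\phi(X_{\overline U_j}))$ avoid a fixed smaller closed disk $D$ around $x$. By \eqref{eq:supp}, $P_VF_{U_j}=0$ for every open $V\subset D$. So a subsequence of the $U_j$ is a probe at $p$ with $b(x)=0$. This contradicts the fact that every probe at $p$ has support $\{x\}$. \qed

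\section{The proof of Proposition \ref{prop:quad}}\label{sec:quad}

A half without bends is a straight segment. So $\overline\Omega$ is the polygon with vertices $(0,0)$, $(a,0)$, $(d,d)$ and $(0,b)$, and $\overline{\Omega'}$ has the same form with parameters $a'$, $b'$ and $d'$. Equality of volumes gives $d(a+b)=d'(a'+b')$. It therefore suffices to prove that $\{a,b\}=\{a',b'\}$. We do this with an Euler characteristic, following the idea of Hutchings \cite{hut}.

For a smooth compact nondegenerate star-shaped domain $Y\subset\RR^4$, let $CH^L(Y)$ be its filtered positive $S^1$-equivariant symplectic homology over $\mathbb Q$. Write $\lambda Y$ for the dilation which multiplies actions by $\lambda$. We use the following properties, from \cite{gh,gu}.
\begin{itemize}
\item $CH^L(Y)$ is the homology of a complex generated by the good closed Reeb orbits of action at most $L$, graded by the Conley--Zehnder index. The natural map $CH^{L'}(Y)\to CH^L(Y)$ is an isomorphism if no orbit has action in $[L',L]$.
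\item A symplectic embedding of $Y$ into the interior of $Y'$ induces a graded map $CH^L(Y')\to CH^L(Y)$. These maps are functorial and invariant under isotopy of embeddings.
\item $CH^L(\lambda Y)\cong CH^{L/\lambda}(Y)$. For $\lambda>1$, the inclusion $Y\subset\lambda Y$ induces the natural map $CH^{L/\lambda}(Y)\to CH^L(Y)$.
\end{itemize}

Fix $L>0$ which is not an integer multiple of any of $a,b,d,a',b',d'$. Approximate $X_\Omega$ from the inside by a smooth toric domain whose profile consists of two segments with distinct irrational slopes, joined near $(d,d)$ by a short arc with nonzero curvature in its interior.

The closed Reeb orbits of this domain are of two kinds. First there are the iterates of the two circles over the axes. They are nondegenerate and elliptic, and the circles have actions close to $a$ and $b$. Then there is a Morse--Bott circle of orbits for each point $y$ of the short arc and each integer outward normal $m$ at $y$. These orbits have action $\ip my$. The normals are uniformly transverse to the lines orthogonal to $y$, so for actions below $2L$ the vectors $m$ are bounded independently of the approximation. These actions are therefore close to $d\deg m\in d\ZZ$.

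After a small perturbation, each Morse--Bott circle of action below $2L$ is replaced by two good orbits whose indices have opposite parities. Thus, for every $\lambda>1$ close enough to $1$, there is a nondegenerate $Y$ with $Y\subset X_\Omega\subset\operatorname{int}(\lambda Y)$, with no actions in $[L/\lambda^2,L]$, and with
$$\chi\bigl(CH^L(Y)\bigr)=-\lfloor L/a\rfloor-\lfloor L/b\rfloor.$$
Choose $Y'$ for $X_{\Omega'}$ in the same way, with the same $\lambda$.

Let $\phi_u\colon uX_\Omega\to uX_{\Omega'}$ be the conjugate of $\phi$ by the dilation. The composition
$$Y\xrightarrow{\ \phi\ }\lambda Y'\xrightarrow{\ \phi_\lambda^{-1}\ }\lambda^2Y$$
is isotopic to the inclusion through the embeddings $\phi_u^{-1}\circ\phi$, $1\le u\le\lambda$. So the isomorphism $CH^L(\lambda^2Y)\to CH^L(Y)$ factors through $CH^L(\lambda Y')\cong CH^L(Y')$. By symmetry, $CH^L(Y)$ and $CH^L(Y')$ have the same dimension in each degree. Hence
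$$\lfloor L/a\rfloor+\lfloor L/b\rfloor=\lfloor L/a'\rfloor+\lfloor L/b'\rfloor$$
for all $L>0$ outside a discrete set. The first jump of the two sides gives $\min\{a,b\}=\min\{a',b'\}$. Cancelling the corresponding terms gives $\max\{a,b\}=\max\{a',b'\}$. \qed

\section{Proof of Theorem \ref{thm:high}}

The idea is to interchange two coordinates on only part of the domain, using a unitary rotation which depends on a third action variable. Rotations of this kind also underlie Chekanov's isotopies between product tori \cite{chek}.

First let $n=3$. For $i=1,2$ set
$$\Omega_i=\{x\in\RR^3_{\ge0}\mid x_1+x_2+x_3<4,\ \ x_1<3,\ \ x_i+2x_3<6\}.$$
Each $X_{\Omega_i}$ is an intersection of three convex subsets of $\RR^6$. The second inequality follows from the first when $x_3\ge1$, and the third follows from the first when $x_3\le2$. Consider the slices of $X_{\Omega_1}$ and $X_{\Omega_2}$ over a fixed value of $z_3$, and put $x_3=\pi|z_3|^2$.
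\begin{itemize}
\item For $x_3\le1$ the two slices are equal.
\item For $1\le x_3\le2$ both slices are the same round ball.
\item For $x_3\ge2$ the slices are interchanged by $(z_1,z_2)\mapsto(z_2,z_1)$.
\end{itemize}

Let $\rho\colon\RR\to[0,1]$ be a smooth function which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Consider the Hamiltonian
$$H(z)=\rho(\pi|z_3|^2)\cdot\frac\pi4|z_1-z_2|^2.$$
Its time-one map preserves $x_3$. It acts on $(z_1,z_2)$ by the unitary map which fixes $z_1+z_2$ and rotates $z_1-z_2$ through the angle $\pi\rho(x_3)$. This map is the identity for $x_3\le1$, it preserves round balls, and it is the interchange of $z_1$ and $z_2$ for $x_3\ge2$. So the time-one map takes $X_{\Omega_1}$ onto $X_{\Omega_2}$.

Each of the three inequalities defines a facet of $\overline\Omega_i$. A permutation taking $\Omega_1$ to $\Omega_2$ must preserve the facet $x_1=3$, and so it fixes the first coordinate. It must also take the facet $x_1+2x_3=6$ to the facet $x_2+2x_3=6$, which is then impossible. For $n>3$ the same argument applies to $\Omega_i\times[0,10)^{n-3}$. \qed

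\end{document}
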